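\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\ex}{{\bf E}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rnae}{r_k^{\rm NAE}}
\newcommand{\mono}{{\rm mono}}
\newcommand{\del}{{\rm del}}

\begin{document}

\title{The exact 2-colorability threshold\\ of random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A random $k$-uniform hypergraph with $n$ vertices and $rn$ edges ceases to be 2-colorable at a critical density $r_k$. The best known bounds on $r_k$ differ by an additive constant. We determine $r_k$ exactly for all sufficiently large $k$: it equals the value predicted by survey propagation, and so does the threshold of random NAE $k$-SAT. The proof counts clusters of colorings by adding one vertex at a time. For every $k\ge3$ we show that the prediction is an upper bound, and that $r_k$ is given by the M\'ezard--Parisi variational formula.
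\end{abstract}

\section{Introduction}

A {\em $k$-uniform hypergraph} consists of a finite set of vertices and a collection of edges, each containing $k$ vertices. A coloring of the vertices with two colors is {\em proper} if both colors occur in every edge. A hypergraph with a proper coloring is called {\em 2-colorable}. We write $H_k(n,m)$ for the hypergraph on $n$ vertices with $m$ independent, uniformly random edges. Throughout, $k\ge3$ is fixed, and an event holds {\em with high probability} (w.h.p.) if its probability tends to 1 as $n\to\infty$. Our subject is the following question.
\begin{center}
For exactly which densities $r$ is $H_k(n,rn)$ 2-colorable w.h.p.?
\end{center}

Friedgut~\cite{Fri} showed that the transition is sharp around a density that might depend on $n$. Following Carenini's proof of the satisfiability conjecture~\cite{Car}, Zakharov~\cite{Zak} recently removed this dependence. Thus there is a constant $r_k$ such that $H_k(n,rn)$ is w.h.p.\ 2-colorable for $r<r_k$ and w.h.p.\ not 2-colorable for $r>r_k$. He also proved that random Not-All-Equal (NAE) $k$-SAT, in which each occurrence of a vertex carries a random sign, has a threshold $\rnae$, and that
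\begin{equation}\label{eq:zak}
r_k\le\rnae \qquad\mbox{for all } k\ge3 \enspace.
\end{equation}

These results do not locate the threshold. A first moment calculation gives $r_k\le2^{k-1}\ln2-(\ln2)/2$. After lower bounds of order $2^k/k^2$ by Alon and Spencer and of order $2^k/k$ by Achlioptas, Kim, Krivelevich and Tetali (see~\cite{AKKT}), Achlioptas and Moore~\cite{AM} used the second moment method to prove
\begin{equation}\label{eq:am}
r_k\ge2^{k-1}\ln2-\frac{\ln2}2-\frac12-o_k(1)\enspace.
\end{equation}
The best bounds since then have been
\begin{equation}\label{eq:known}
2^{k-1}\ln2-\ln2-o_k(1)\;\le\; r_k\;\le\;2^{k-1}\ln2-\frac{\ln2}2-\frac14+o_k(1)\enspace.
\end{equation}
The lower bound is due to Coja-Oghlan and Zdeborov\'a~\cite{CZ}. The upper bound, noted in~\cite{Zak}, combines~\eqref{eq:zak} with the work of Coja-Oghlan and Panagiotou~\cite{CP}, who found $\rnae$ up to an error of $2^{-(1-o_k(1))k}$. Ding, Sly and Sun found exact thresholds, for large $k$, for random {\em regular} NAE $k$-SAT~\cite{DSS1} and for random $k$-SAT~\cite{DSS2}. In the latter work, the fluctuations of the degrees are a major difficulty.

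Here we determine $r_k$ and $\rnae$ exactly for large $k$. The answer is the one predicted by the survey propagation method of statistical physics~\cite{MPZ,CNRZ,GDSZ}. To state it, let $d$ be Poisson with mean $kr$, and let $x_{aj}$ and $x_j$ be independent variables with a common law $\pi$ on $[0,1/2]$. Put
\begin{equation}\label{eq:sp}
u_a=\prod_{j=1}^{k-1}x_{aj},\quad P=\prod_{a=1}^d(1-u_a),\quad Q=\prod_{a=1}^d(1-2u_a),\quad \hat x=\frac{P-Q}{2P-Q}\enspace.
\end{equation}
Start from the point mass at $1/2$ and repeatedly replace $\pi$ by the law of $\hat x$. The resulting laws decrease to a limit $\pi_r$. With $\pi=\pi_r$, define
\[
\Sigma(r)=\ex\ln(2P-Q)-(k-1)\,r\,\ex\ln(1-2x_1\cdots x_k)\enspace,
\]
and let $r_k^*=\inf\{r>0:\Sigma(r)<0\}$.

\begin{theorem}\label{thm:main}
For all $k\ge3$ we have $r_k\le\rnae\le r_k^*$. There is a constant $k_0$ such that for all $k\ge k_0$,
\[
r_k=\rnae=r_k^*\enspace.
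\]
In particular, up to an error of $k^{O(1)}4^{-k}$, both thresholds equal
\begin{equation}\label{eq:expansion}
2^{k-1}\ln2-\frac{\ln2}2-\frac14-\frac{(3k^2-15k+8)\ln2+6k-9}{48}\,2^{-k}\enspace.
\end{equation}
\end{theorem}

Some restriction on $k$ is expected. Gabri\'e, Dani, Semerjian and Zdeborov\'a~\cite{GDSZ} argue that survey propagation gives the wrong threshold for $k=3$ and $k=4$. Our second result holds for every $k$, at the price of a less explicit answer. It rests on Panchenko's formula for the free energy~\cite{Pan1}, whose functional ${\cal P}$ we recall in~\eqref{eq:mp}. It is the analogue for hypergraphs of his characterization of the $k$-SAT threshold~\cite{Pan2}.

\begin{theorem}\label{thm:all}
For all $k\ge3$,
\[
r_k=\inf\{r>0:\ {\cal P}(r,\beta,{\cal T})<0\mbox{ for some $\beta>0$ and some trial ${\cal T}$}\}\enspace.
\]
\end{theorem}

\section{The Poisson model and the cavity method}

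We work with the hypergraph $G(n,r)$ on $[n]$. It has a Poisson number of edges with mean $rn$, and these are independent uniform elements of $[n]^k$. With probability bounded away from zero no edge repeats a vertex, and on this event $G(n,r)$ is $H_k(n,m)$ with $m=rn+o(n)$ w.h.p. Hence, if $G(n,r)$ is w.h.p.\ 2-colorable then $r\le r_k$, and if it is w.h.p.\ not 2-colorable then $r\ge r_k$. Conversely, for $r<r_k$ it is 2-colorable with probability bounded away from zero. The same remarks apply to NAE $k$-SAT.

The colors are $+1$ and $-1$, and $\mono(G)$ is the least number of monochromatic edges in a coloring of $G$. We put $q=2^{1-k}$. In estimates involving $k$, the symbol $O(\cdot)$ hides an absolute constant and $\tO(\cdot)$ hides a fixed power of $k$. The letter $K$ denotes constants that depend only on $k$, and $o(1)$ refers to $n\to\infty$.

We use four standard facts about a Poisson process with an expected number $\lambda$ of points $T_a$, each distributed as $T$ (see~\cite{LP}). The first is
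\begin{equation}\label{eq:poisson}
\ex\prod_a(1+g(T_a))=\exp(\lambda\,\ex g(T))\enspace.
\end{equation}
The second is Mecke's formula: an expected sum over the points equals $\lambda$ times the expected contribution of one extra, independent point. Finally, let $\nabla F$ be the change in a functional $F$ caused by an extra point. Then $\frac{\rm d}{{\rm d}\lambda}\ex F=\ex\nabla F$ and ${\rm Var}\,F\le\lambda\,\ex(\nabla F)^2$. In particular $\mono(G(n,r))$ has variance at most $rn$.

\subsection{Survey propagation}

Near the threshold, the proper colorings fall into well-separated clusters, and within a cluster most vertices are frozen to one color. Suppose that in a random cluster the neighbors of a new vertex behave independently, each being frozen to $+$ with probability $x_{aj}$ and to $-$ with the same probability. Then the cluster extends to the new vertex with probability $2P-Q$. Given that it extends, the new vertex is frozen to $+$ with probability $\hat x$. This suggests that there are about $\e^{n\Sigma(r)}$ clusters. Our main task is to justify the supposition.

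With $\theta=Q/P=\prod_a(1-2u_a)/(1-u_a)$ we have
\[
\hat x=\frac{1-\theta}{2-\theta}\enspace,\qquad 1-2\hat x=\frac\theta{2-\theta}\le\theta\enspace.
\]
Thus $\hat x$ increases with $d$ and with each $x_{aj}$. It follows that the iterates $\pi_r^{(R)}$, $R=0,1,\ldots$, decrease stochastically to a fixed point $\pi_r$, and that $\pi_r$ increases with $r$.

\subsection{The M\'ezard--Parisi formula}

A {\em trial} ${\cal T}$ consists of a depth $b\ge1$, parameters $0<\mu_0<\cdots<\mu_{b-1}<1$, and a measurable map $h:[0,1]^b\to[0,1]$. Let $(V_\alpha)_{\alpha\in\mathbb N^b}$ be the normalized Ruelle probability cascade with these parameters. For each index $i$, place independent uniform $[0,1]$ variables on the non-root nodes of the tree with leaves $\mathbb N^b$. Let $m^i_\alpha(+)=1-m^i_\alpha(-)$ be the value of $h$ at the $b$ variables on the path to $\alpha$. With $c=1-\e^{-\beta}$ and $d$ as above, set
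\begin{align}
{\cal P}(r,\beta,{\cal T})={}&\ex\ln\sum_\alpha V_\alpha\sum_{\sigma=\pm}\prod_{a=1}^d\Bigl(1-c\prod_{j=1}^{k-1}m_\alpha^{a,j}(\sigma)\Bigr)\nonumber\\
&-(k-1)\,r\,\ex\ln\sum_\alpha V_\alpha\Bigl(1-c\sum_{\sigma=\pm}\prod_{j=1}^km^j_\alpha(\sigma)\Bigr)\enspace.\label{eq:mp}
\end{align}
The next result is needed only for Theorem~\ref{thm:all}.

\begin{lemma}\label{lem:mp}{\rm\cite[Theorem 2.4]{Pan1}}
Let $E(\sigma)$ be the number of monochromatic edges of $G(n,r)$ under the coloring $\sigma$. For all $r,\beta\ge0$,
\[
\lim_{n\to\infty}\frac1n\,\ex\ln\sum_\sigma\e^{-\beta E(\sigma)}=\inf_{\cal T}{\cal P}(r,\beta,{\cal T})\enspace.
\]
\end{lemma}

\section{Proof outline}

We reduce the two theorems to five lemmata. Let
\[
r_0=2^{k-1}\ln2-2\enspace,\qquad I=[r_0,\,r_0+2]\enspace.
\]
By~\eqref{eq:am}, $r_k>r_0+1$ for large $k$. This is the only second moment estimate that we use. The first lemma is a calculation.

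\begin{lemma}\label{lem:zero}
For $k\ge k_0$, the function $\Sigma$ is continuous and strictly decreasing on $I$. It has a zero in the interior of $I$, which differs from~\eqref{eq:expansion} by $\tO(4^{-k})$.
\end{lemma}

The upper bound uses the interpolation method of Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}. Similar bounds appear in~\cite{CKS} for regular hypergraphs and in~\cite{AV} for $k$-SAT.

\begin{lemma}\label{lem:upper}
For all $k\ge3$, if $\Sigma(r)<0$ then $r_k\le r$ and $\rnae\le r$.
\end{lemma}

For the lower bound we count clusters. Join two proper colorings of a hypergraph $G$ if they differ on at most a tenth of the vertices. The connected components of the resulting graph are the {\em clusters} of $G$, and $N(G)$ is their number. A single edge can reduce $N(G)$ to zero, so we allow edges to be deleted at a price. For $0<t\le t_0$, where $t_0=t_0(k)$ is small, define
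\[
Z(G)=1+\sum_{A}t^{|A|}\,N(G-A)\enspace,\qquad F_n(r)=\frac1n\,\ex\ln Z(G(n,r))\enspace,
\]
where $A$ ranges over all sets of edges of $G$.

\begin{lemma}\label{lem:count}
Let $k\ge k_0$ and $t\le t_0$.
\begin{enumerate}
\item[(a)] For $r\in I$, the difference $n^{-1}\ln Z(G(n,r))-F_n(r)$ tends to $0$ in probability.
\item[(b)] For $h\ge0$ we have $F_n(r+h)\ge F_n(r)+h\ln t$.
\item[(c)] $\liminf_n F_n(r_0)\ge2^{-k-1}$.
\end{enumerate}
\end{lemma}

The next lemma is the heart of the paper. It says that whenever there are exponentially many clusters, survey propagation counts them correctly.

\begin{lemma}\label{lem:cavity}
Let $k\ge k_0$, $t\le t_0$ and $r\in I$. If $\liminf_nF_n(r)>2^kt$, then
\[
\limsup_{n\to\infty}|F_n(r)-\Sigma(r)|\le K\,t^{1/3}\enspace.
\]
\end{lemma}

These two lemmata will produce colorings with $o(n)$ monochromatic edges. The last lemma turns them into proper colorings at any smaller density.

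\begin{lemma}\label{lem:delete}
For all $k\ge3$, if $\mono(G(n,r))/n\to0$ in probability then $r\le r_k$.
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
The first assertion follows from~\eqref{eq:zak} and Lemma~\ref{lem:upper}. Let $k\ge k_0$. Since $r_k^*\ge r_k>r_0$, the zero in Lemma~\ref{lem:zero} is $r_k^*$. It remains to show that $r\le r_k$ for every $r\in[r_0,r_k^*)$.

Put $c=\min\{2^{-k-1},\Sigma(r)\}>0$, and take any $t\le t_0$ with $2^kt<c/4$ and $Kt^{1/3}\le c/2$. We claim that $\liminf F_n(r')\ge c/2$ for all $r'\in[r_0,r]$. This holds at $r_0$ by Lemma~\ref{lem:count}(c). Suppose it holds at $r'$, and let $0\le h\le c/(4\ln(1/t))$ with $r'+h\le r$. Lemma~\ref{lem:count}(b) gives $\liminf F_n(r'+h)\ge c/4>2^kt$. Lemma~\ref{lem:cavity} therefore applies, and improves this to
\[
\liminf F_n(r'+h)\ge\Sigma(r'+h)-c/2\ge c/2\enspace.
\]
Finitely many such steps prove the claim.

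Hence w.h.p.\ $G=G(n,r)$ has $Z(G)>2$, and it also has at most $2^{k-1}n$ edges. For any hypergraph with so few edges and any $\alpha>0$,
\begin{equation}\label{eq:heavy}
\sum_{|A|>\alpha n}t^{|A|}N(G-A)\le2^{2^kn}\,t^{\alpha n}\enspace.
\end{equation}
This is less than 1 for $\alpha=2^k/\ln(1/t)$. So w.h.p.\ $G-A$ is 2-colorable for some $A$ with $|A|\le\alpha n$. Since $t$ can be arbitrarily small, $\mono(G)/n\to0$ in probability, and Lemma~\ref{lem:delete} gives $r\le r_k$. \qed

\medskip\noindent{\bf Proof of Theorem~\ref{thm:all}.}
We have
\[
-\beta\,\mono(G)\le\ln\sum_\sigma\e^{-\beta E(\sigma)}\le n\ln2-\beta\,\mono(G)\enspace.
\]
If ${\cal P}(r,\beta,{\cal T})<0$ for some $\beta$ and ${\cal T}$, then Lemma~\ref{lem:mp} and the first inequality show that $\ex\,\mono(G)$ grows linearly. Its variance is at most $rn$, so $r\ge r_k$. Otherwise the second inequality gives $\limsup\ex\,\mono(G)/n\le(\ln2)/\beta$ for every $\beta$, and $r\le r_k$ by Lemma~\ref{lem:delete}. \qed

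\section{Proof of Lemma~\ref{lem:zero}}

Let $r\in I$, and let $\pi$ be any law on $[0,1/2]$ with mean at least $1/2-q$. Write $u$ for $u_1$. Then $u\le q$ and $kr\,\ex u=k\ln2+\tO(q)$, so~\eqref{eq:poisson} gives
\begin{equation}\label{eq:theta}
\ex\theta^j=(q/2)^j\,(1+\tO(q))\qquad(j=1,2,3)\enspace.
\end{equation}
Hence $\ex\hat x\ge(1-q)/2$. By induction, every $\pi_r^{(R)}$ has mean at least $(1-q)/2$, and so does $\pi_r$.

Now take $\pi=\pi_r$ and let $m_j=\ex(2x_1)^j$. Expanding the logarithms,
\begin{equation}\label{eq:series}
\Sigma(r)=\ln2+\ex\ln(1-\theta/2)-r\sum_{j\ge1}\frac{q^j}j\Bigl(k\,m_j^{k-1}-(k-1)\,m_j^k\Bigr)\enspace.
\end{equation}

Let $r'<r$ be in $I$. Couple the two recursions so that $d'\le d$ and $x'_{aj}\le x_{aj}$, and let $b=\ex(x_{11}-x_{11}')$. Since $\ex\theta=\exp(-kr\,\ex\frac u{1-u})$ and $\ex(u-u')=O(kq)\,b$,
\[
b\le\ex(\theta'-\theta)\le q\cdot O\bigl(kq\,(r-r')+k^2b\bigr)\enspace.
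\]
So both $b$ and $\ex(\theta'-\theta)$ are $\tO(q^2)(r-r')$. As $0\le m_j-m_j'\le2jb$, equation~\eqref{eq:series} yields
\[
\Sigma(r)-\Sigma(r')=-\bigl(q+\tO(q^2)\bigr)(r-r')\enspace.
\]
This proves continuity and strict monotonicity.

To locate the zero, note that $1-m_1=\ex\frac\theta{2-\theta}=q/4+\tO(q^2)$ and $1-m_j\le j(1-m_1)$. Also $km^{k-1}-(k-1)m^k=1-\binom k2(1-m)^2+\tO((1-m)^3)$ on $[0,1]$. Therefore
\begin{equation}\label{eq:second}
\Sigma(r)=\ln2+r\ln(1-q)-\frac{\ex\theta}2+\frac{k(k-1)\ln2-1}{32}\,q^2+\tO(q^3)\enspace.
\end{equation}
By~\eqref{eq:theta}, $\Sigma$ thus has a zero at $r=2^{k-1}\ln2-(\ln2)/2-1/4+\tO(q)$. At this density $\ex\frac u{1-u}=q+q^2-(k-1)q^2/4+\tO(q^3)$, whence
\[
\ex\theta=\frac q2+\frac{k\,((k-3)\ln2+1)}8\,q^2+\tO(q^3)\enspace.
\]
Substituting this into~\eqref{eq:second} and using $-1/\ln(1-q)=1/q-1/2-q/12+O(q^2)$ gives~\eqref{eq:expansion}. \qed

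\section{Proof of Lemma~\ref{lem:upper}}

We treat both problems at once. An {\em ordinary} entry of an edge is a uniformly random vertex or, for NAE $k$-SAT, a uniformly random literal. A {\em phantom} entry has its own parameter $x\sim\pi_r$ and a random value, equal to $+$, $-$ or $0$ with probabilities $x$, $x$ and $1-2x$. For $s\in[0,1]$, take independent Poisson numbers of edges of three kinds:
\begin{itemize}
\item $k$ ordinary entries, with mean $srn$;
\item one ordinary entry and $k-1$ phantoms, with mean $(1-s)krn$;
\item $k$ phantoms, with mean $s(k-1)rn$.
\end{itemize}
An edge is violated if its entries are all $+$ or all $-$. Given the values of the phantoms, let $E$ be the least number of violated edges over all colorings. Fix $y>0$ and put $\varphi(s)=\ex\ln\ex'\e^{-yE}$, where $\ex'$ averages over the values of the phantoms only.

A new edge raises $E$ by one if all optimal colorings violate it, and otherwise leaves $E$ unchanged. So it changes $\ln\ex'\e^{-yE}$ by
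\[
\ln(1-c\kappa)=-\sum_{p\ge1}\frac{c^p\kappa^p}p\enspace,\qquad c=1-\e^{-y}\enspace.
\]
Here $\kappa$ is the probability that $E$ rises, when the law of the old phantom values is weighted by $\e^{-yE}$.

Take $p$ independent samples from this weighted law. For $\tau\in\{+,-\}^p$, let $\rho_\tau$ be the probability that an ordinary entry has, for every $i\le p$, the value $\tau_i$ in all optimal colorings of the $i$th sample. Let $a=\ex x^p$. For the first kind of edge, the mean of $\kappa^p$ is at least the mean of $\sum_\tau\rho_\tau^k$. For the other two kinds it equals the mean of $\sum_\tau\rho_\tau a^{k-1}$ and of $\sum_\tau a^k$, respectively. Since
\[
\rho^k-k\rho\,a^{k-1}+(k-1)a^k\ge0\qquad\mbox{for all }\rho,a\ge0\enspace,
\]
we obtain $\varphi'(s)\le0$.

At $s=0$ the vertices are independent, and each can satisfy all its edges with $\ex'$-probability $2P-Q$. So $\varphi(0)\le n\,\ex\ln(2P-Q+\e^{-y})$. On the other hand,
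\[
\varphi(1)\ge-y\,\ex\,\mono(G)+(k-1)rn\,\ex\ln(1-2x_1\cdots x_k)\enspace,
\]
where $G$ is the instance formed by the edges of the first kind. If $\Sigma(r)<0$ and $y$ is large, then $\varphi(1)\le\varphi(0)$ forces $\ex\,\mono(G)$ to grow linearly. Its variance is at most $rn$, so $\mono(G)>0$ w.h.p. \qed

\section{Proof of Lemma~\ref{lem:count}}

\subsection{The geometry of clusters}

We need crude versions of the known facts that clusters are far apart and mostly frozen (compare~\cite{MMZ,ART,CZ}). Let $\delta=2^{-k/20}$. Fix $\eps=\eps(k)>0$ so small that $2^k\eps+2\eps\ln(1/\eps)\le q$, and call a coloring {\em nearly proper} if it has at most $\eps n$ monochromatic edges. We take $t_0\le1/3$ so small that the bound~\eqref{eq:heavy} is at most $\e^{-n}$ for $\alpha=\eps$.

A vertex is {\em frozen} in a cluster if it has the same color throughout the cluster, and {\em free} otherwise. A hypergraph $G$ on $[n]$ is {\em good} if it has at most $2^{k-1}n$ edges and the following hold.
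\begin{enumerate}
\item[(i)] Every nearly proper coloring $\sigma$ has $|\sum_w\sigma_w|\le2^{-k/2}n$.
\item[(ii)] If two nearly proper colorings differ on $\alpha n$ vertices, then $\alpha$ is within $\delta$ of $0$, $1/2$ or $1$.
\item[(iii)] If $|A|\le\eps n$, then every cluster of $G-A$ has at most $\delta n$ free vertices.
\end{enumerate}

\begin{lemma}\label{lem:good}
For $k\ge k_0$, the probability that $G(n,r)$ is not good is exponentially small in $n$, uniformly for $|r-2^{k-1}\ln2|\le3$.
\end{lemma}

\begin{proof}
The bound on the number of edges is clear. By the Chernoff bound, a subset of $[n]^k$ of density $p$ contains at most $2\eps n$ edges with probability at most
\[
\eps^{-2\eps n}\,\e^{-(1-\eps)rpn}\le\e^{(q-rp)n}\enspace.
\]
We combine this with $rq\ge\ln2-3q$ in three union bounds. In each case it suffices to show that the exponential rate is bounded above by a negative constant. Write $\mu=2^{-k/2}$, and let $h$ be the binary entropy function.

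(i) The monochromatic tuples of any coloring have density at least $q$. If $|\sum\sigma_w|>\mu n$, they have density at least $q(1+\binom k2\mu^2)$. The rate is then at most $4q-\frac12\binom k22^{-k}<0$.

(ii) We may assume that both colorings satisfy (i) and, negating one of them, that $\alpha\le1/2$. The two color classes on which they agree have density at most $(1-\alpha+\mu)/2$ each. The two on which they disagree have density at most $(\alpha+\mu)/2$ each. So the tuples that are monochromatic under at least one coloring have density at least $q\,(2-(1-\alpha+\mu)^k-(\alpha+\mu)^k)$. There are at most $2^n\e^{h(\alpha)n}$ pairs, so for $\alpha\ge\delta$ the rate is at most
\[
h(\alpha)-(1-\e^{-0.99k\alpha})\ln2+O(0.51^k)\enspace.
\]
The sum of the first two terms is at most $0.1k\alpha-0.4k\alpha$ on $[\delta,1/k]$, at most $0.33-0.4$ on $[1/k,\,0.1]$, and at most $-2\delta^2+\e^{-0.099k}$ on $[0.1,\,1/2-\delta]$. So the rate is at most $-\delta^2$ throughout.

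(iii) Assume (i) and (ii). Then any two members of a cluster of $G-A$ differ on at most $\delta n$ vertices. Suppose the cluster of $\sigma$ has more than $\delta n$ free vertices. Taking a union of sets on which other members differ from $\sigma$, we obtain a set $U$ of size $\beta n$ with $\delta<\beta\le2\delta$.

Consider a tuple with exactly one entry $w$ in $U$, all of whose other entries have color $-\sigma_w$. Some member of the cluster flips $w$ and agrees with $\sigma$ outside $U$, and so makes this tuple monochromatic. Hence every edge of this form lies in $A$, as does every edge that is monochromatic under $\sigma$. These tuples have total density at least $q+k\beta(1/2-3\delta)^{k-1}\ge q(1+0.9k\beta)$. The union bound over $\sigma$ and $U$ has rate at most $4q+h(\beta)-0.6k\beta\le-\delta$. \qed
\end{proof}

Let $G$ be good and $|A|\le\eps n$. Each cluster of $G-A$ has at least $(1/2-2\delta)n$ vertices frozen to each color. It has diameter at most $\delta n$, and distance at least $(1/2-\delta)n$ from every other cluster. Consequently, clusters neither split nor merge when we add edges or one new vertex. Each either disappears or becomes the cluster of all its proper extensions.

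\subsection{The main proof}

For any hypergraph $G$ and any new edge $e$, the terms with $e\in A$ show that $Z(G+e)\ge tZ(G)$. This proves (b).

If $G$ is good, the preceding paragraph and~\eqref{eq:heavy} also give $Z(G+e)\le3Z(G)$. A hypergraph with $m$ edges always has $0\le\ln Z\le n+m+1$. So by Lemma~\ref{lem:good} the variance of $\ln Z$ is at most linear in $n$. This proves (a).

For (c), obtain $G(n,r_0+1)$ by adding a Poisson number of edges, with mean $n$, to $G=G(n,r_0)$. If $G$ is good, a new edge destroys a given cluster with probability at least $2(1/2-2\delta)^k\ge2^{-k}$. The result is therefore 2-colorable with probability at most $N(G)\exp(-2^{-k}n)$. But $r_0+1<r_k$. So $N(G)\ge\exp(2^{-k-1}n)$ with probability bounded away from zero. Since $Z(G)\ge N(G)$, part (c) follows from (a). \qed

\section{Proof of Lemma~\ref{lem:cavity}}

We introduce three quantities that measure the failure of the survey propagation picture, and show that adding a vertex contracts them. Such use of the cavity method, starting from a crude estimate on overlaps, is in the spirit of Talagrand~\cite{Tal}. We then evaluate $F_n$ from its increments, as in Aizenman, Sims and Starr~\cite{ASS}.

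\subsection{Preliminaries}

Let $G=G(n,r)$. A {\em pair} $\omega=(A,C)$ consists of a set of edges $A$ and a cluster $C$ of $G-A$. It has weight $t^{|A|}$, and $\av\cdot$ denotes the weighted average over all pairs. Put $\eta_w=\pm1$ if $w$ is frozen to $\pm$ in $C$, and $\eta_w=0$ if $w$ is free.

\paragraph{Components.}
A tuple of vertices is {\em live} if it does not contain frozen vertices of both colors. Join two free vertices if they share a live edge of $G-A$. The connected components of this graph on the free vertices are the {\em components} of $\omega$.

If $G$ is good and $|A|\le\eps n$, then by (iii) the cluster $C$ consists of all proper colorings of $G-A$ that agree with $\eta$ on the frozen vertices. So $C$ is a product over the components. In particular, free vertices in distinct components can be given any combination of colors.

Let $\chi_w$ be the logarithm to base $n$ of the size of the component of $w$, with $\chi_w=0$ for frozen $w$. Let $\gamma=n^{-1}\sum_w\chi_w$. A component is {\em large} if its size exceeds $\sqrt n$. At most $2\gamma n$ vertices lie in large components, so
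\begin{equation}\label{eq:same}
\Pr[\mbox{two random vertices lie in one component}]\le4\gamma^2+n^{-1/2}\enspace.
\end{equation}

\paragraph{Local estimates.}
Fix an integer $R$. If the depth-$R$ neighborhood of $w$ in $G$ is a tree, give the value $1/2$ to the vertices at depth $R$ and apply~\eqref{eq:sp} towards the root. Call the result $x_w$. Otherwise put $x_w=1/2$. By the usual local convergence to a Poisson Galton--Watson tree, the empirical law of the $x_w$ converges in probability to $\pi_r^{(R)}$. Define
\[
\xi_w=\bigl(\one\{\eta_w=+1\}-x_w,\ \one\{\eta_w=-1\}-x_w\bigr)\in\mathbb R^2\enspace.
\]
A bar will denote an average over $w\in[n]$, as in $\bar x$ and $\bar\xi$.

\paragraph{States.}
Fix an integer $L$. Choose $i$ uniformly from $\{0,\ldots,L-1\}$, and then choose $i$ independent uniform vertices, the {\em pins}. The {\em state} $s$ of a pair is the restriction of $\eta$ to the pins. We use the pinning lemma of~\cite{Mon,CKPZ}, and recall its proof.

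\begin{lemma}\label{lem:pin}
Let $w_1,\ldots,w_j$ be independent uniform vertices. The expected total variation distance between the law of $(\eta_{w_1},\ldots,\eta_{w_j})$ given $s$ and the product of its marginals is at most $j/\sqrt L$.
\end{lemma}

\begin{proof}
Let $h_i\in[0,\ln3]$ be the expected entropy of $\eta_{w_1}$ given the values at $i$ pins. By the chain rule, the expected relative entropy of the two laws is $L^{-1}\sum_{i<L}\sum_{a<j}(h_i-h_{i+a})\le\binom j2(\ln3)/L$. Now apply Pinsker's inequality. \qed
\end{proof}

A superscript $s$ denotes the conditional average given the state, and $p_w^\pm$ is the conditional probability that $\eta_w=\pm1$. Let $D^s=n^{-1}\sum_w|\xi_w^s|^2$, so that $|\bar\xi^s|^2\le D^s$. Our three quantities are
\[
\Gamma_n=\ex\av\gamma\enspace,\qquad D_n=\ex\av{D^s}\enspace,\qquad M_n=\ex\av{|\bar\xi|^2}\enspace.
\]

\paragraph{The new vertex.}
Let $G'$ be $G$ with a new vertex $v$ and a {\em star} of new edges $(v,T_1),\ldots,(v,T_d)$. Here $d$ is Poisson with mean $\lambda=kr$, and the tuples $T_a$ are independent and uniform in $[n]^{k-1}$. Note that $\lambda q=O(k)$.

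In $G(n+1,r)$ the expected number of edges avoiding a given vertex is $rn-(k-1)r+o(1)$. The expected number containing it once is $\lambda+o(1)$, and more than once $o(1)$. A bounded change in a Poisson mean of order $n$ changes the law by $o(1)$ in total variation. So, ignoring the order within edges, $G'$ can be coupled to equal $G(n+1,r)$, with the same pins, w.h.p. Primes will denote quantities defined in $G'$, and $\ex_*$ is the expectation over the star.

For a tuple $T$ let $u(T)=\prod_{w\in T}x_w$. Define $P,Q,\theta,\hat x$ as before, with $u_a=u(T_a)$, and let $z=2P-Q\ge P$. W.h.p.\ $\hat x$ is the estimate of depth $R+1$ at $v$, which is at most the estimate $x'_v$ of depth $R$. Hence $\ex|\hat x-x_v'|\to0$ as $n\to\infty$ and then $R\to\infty$.

\paragraph{Error terms.}
We write $\nu$ for any term, random or not, with
\[
\limsup_{L,R\to\infty}\ \limsup_{n\to\infty}\ \ex|\nu|\le Kt\enspace.
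\]
Until Section~\ref{sec:incr}, every variable whose expectation we take is bounded by $K^{d+1}$, so these variables are uniformly integrable. Thus events of probability $o(1)$ can be ignored. Likewise, an error that tends to zero in probability in the above limit is of type $\nu$, even after division by $P\ge(1-q)^d$.

Accordingly, we assume that $G$ and $G'$ are good and that $\bar x,\bar x'\ge1/2-q$. By the hypothesis of the lemma and Lemma~\ref{lem:count}(a), we may also assume that $Z(G)\ge\exp(2^ktn)$. We ignore pairs with $|A|>\eps n$, whose mass is exponentially small by~\eqref{eq:heavy}. We also ignore states of mass below $1/n$, whose total mass is at most $3^L/n$. The remaining pairs have $\gamma\le\delta$ and $|\bar\xi|=O(\delta)$, and similarly $|\bar\xi'|=O(\delta)$.

\subsection{The star in a fixed state}

For a given pair, let $Y^+$ be the indicator that no tuple $T_a$ is entirely frozen to $+$, and define $Y^-$ likewise. Put
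\[
Y^0=Y^+Y^-,\qquad Y=Y^++Y^--Y^0,\qquad\Psi^\pm=Y^\pm-Y^0-\hat xY\enspace,
\]
and $\Psi=(\Psi^+,\Psi^-)$. Let $y^\pm,y^0,y,\psi$ be the means of these variables when the entries of the tuples are independent with marginals $p_w^\pm$. By Lemma~\ref{lem:pin}, they approximate the true conditional means given $s$. With $u^\pm(T)=\prod_{w\in T}p_w^\pm$ we have
\[
y^\pm=\prod_a\bigl(1-u^\pm(T_a)\bigr)\enspace,\qquad y^0=\prod_a\bigl(1-u^+(T_a)-u^-(T_a)\bigr)\enspace.
\]
We measure their deviation from the prediction by
\[
f=(f^+,f^-,f^0)=(y^+-P,\ y^--P,\ y^0-Q)/P\enspace.
\]
Both $y-z$ and $\psi$ are linear in $Pf$ with bounded coefficients, so
\begin{equation}\label{eq:linear}
|y-z|\le\sqrt3\,P|f|\enspace,\qquad|\psi|=O(P|f|)\enspace.
\end{equation}

\begin{lemma}\label{lem:state}
In every state of mass at least $1/n$,
\[
\ex_*|f|^2\le\tO(1)\,|\bar\xi^s|^2+\tO(q)\,D^s\enspace,\qquad\ex_*\bigl[\bar\xi^s\cdot\psi/z\bigr]\le\tO(q)\,D^s\enspace.
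\]
\end{lemma}

\begin{proof}
We first show that $D^s=O(\delta)$. This is where the abundance of clusters is used. Call two pairs {\em close} if their clusters contain colorings at distance at most $\delta n$ or at least $(1-\delta)n$. For each set of edges $A$, at most two clusters of $G-A$ are close to a given pair. The pairs close to it therefore have total weight at most $2(1+t)^{2^{k-1}n}$, an exponentially small fraction of $Z(G)$.

If two pairs are not close, then by (ii) and (iii) their vectors $\eta$ have inner product at most $4\delta n$. Sampling two pairs independently from the state, we get $n^{-1}\sum_w(p_w^+-p_w^-)^2\le5\delta$. Since
\[
2|p_w^\pm-x_w|\le|p_w^+-p_w^-|+(1-p_w^+-p_w^-)+(1-2x_w)\enspace,
\]
it follows that $D^s=O(\delta)$.

In particular, the root mean square of $p_w^\pm$ is at most $1/2+O(\sqrt\delta)$. Let $\|\cdot\|$ be the $L^2$ norm for a uniform tuple $T$. Changing the $k-1$ independent factors one at a time gives
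\begin{equation}\label{eq:ltwo}
\|u^\pm-u\|\le(k-1)\bigl(1/2+O(\sqrt\delta)\bigr)^{k-2}\sqrt{D^s}=\tO(q)\sqrt{D^s}\enspace.
\end{equation}

Now $f^\pm=\prod_a(1+g^\pm(T_a))-1$, where $g^\pm=(u-u^\pm)/(1-u)$. By~\eqref{eq:poisson}, any function $g$ satisfies
\begin{equation}\label{eq:variance}
\ex_*\Bigl(\prod_a(1+g(T_a))-1\Bigr)^2=\e^{2\lambda\ex g}\bigl(\e^{\lambda\|g\|^2}-1\bigr)+\bigl(\e^{\lambda\ex g}-1\bigr)^2\enspace.
\end{equation}
By~\eqref{eq:ltwo}, $\lambda\|g^\pm\|^2=\tO(q)D^s$. Since $g^\pm=u-u^\pm+ug^\pm$ and $u\le q$,
\begin{equation}\label{eq:mean}
\lambda\,\ex g^\pm=\lambda\bigl(\bar x^{k-1}-(\bar p^\pm)^{k-1}\bigr)+\tO(q)\sqrt{D^s}\enspace.
\end{equation}
The first term on the right is $\tO(1)|\bar\xi^s|$. Thus all the exponents in~\eqref{eq:variance} are $\tO(\sqrt\delta)$, and $\ex_*(f^\pm)^2$ obeys the first bound of the lemma.

Similarly $f^0=\theta\,(\prod_a(1+g^0(T_a))-1)$ with $g^0=(2u-u^+-u^-)/(1-2u)$. Weighting the law of the star by $\theta^2$ gives a Poisson process of smaller intensity. We apply~\eqref{eq:variance} to that process, and recall from~\eqref{eq:theta} that $\ex_*\theta^2=O(q^2)$. This gives
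\[
\ex_*(f^0)^2=O(q^2)\,\lambda^2\|g^0\|^2=\tO(q^2)\,D^s\enspace,
\]
and completes the first bound.

For the second bound, we compute
\[
\psi^+-\psi^-=P(f^+-f^-),\qquad\psi^++\psi^-=P\bigl((1-2\hat x)(f^++f^--f^0)-f^0\bigr)\enspace.
\]
Since $1-2\hat x\le\theta$ and $P/z=1/2+O(\theta)$,
\[
\bar\xi^s\cdot\psi/z=\tfrac14(\bar p^+-\bar p^-)(f^+-f^-)+O\bigl(|\bar\xi^s|\,(\theta|f|+|f^0|)\bigr)\enspace.
\]
By Cauchy--Schwarz and the bounds above, the last term has mean $\tO(q)D^s$. Finally, $\ex_*(f^+-f^-)=\e^{\lambda\ex g^+}-\e^{\lambda\ex g^-}$. By~\eqref{eq:mean} and the mean value theorem, this equals
\[
-c\,\lambda\bigl((\bar p^+)^{k-1}-(\bar p^-)^{k-1}\bigr)+\tO(q)\sqrt{D^s}
\]
for some $c\in[1/2,2]$. The first term becomes nonpositive when multiplied by $\bar p^+-\bar p^-$, which reflects the preference of a new vertex for the minority color. The second term contributes $\tO(q)D^s$. \qed
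\end{proof}

\subsection{The star in a fixed cluster}

Fix a pair, and call the entries of the live tuples among $T_1,\ldots,T_d$ the {\em live entries}. There is a {\em clash} if two live entries lie in the same component. There is a {\em touch} if a live entry lies in a large component.

An extension of $C$ that colors $v$ with $+$ requires $Y^+=1$. If there is no clash, this is also sufficient, because all free live entries can be colored $-$ simultaneously. The same holds with the colors exchanged. So $C$ extends only if $Y=1$, and in the absence of a clash it extends exactly when $Y=1$. In that case $v$ is frozen to $\pm$ exactly when $Y^\pm-Y^0=1$. Moreover, the values of $\eta$ on $[n]$ can change only in the components that contain a live entry.

\begin{lemma}\label{lem:comp}
Let $X$ be the sum of $\chi_w$ over the live entries $w$. Then
\[
\ex_*\frac{Y\one_{\rm touch}}P\le\tO(1)\gamma,\quad\ex_*\frac{Y\one_{\rm clash}}P\le\tO(\delta)\gamma+o(1),\quad\ex_*\frac{Y^0X}P\le\tO(q)\gamma\enspace.
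\]
\end{lemma}

\begin{proof}
Each of $Y^\pm/P$ and $Y^0/P$ is a product over the tuples, with factors at most $1/(1-q)$. A tuple is entirely frozen to a given color with probability at least $b=(1/2-2\delta)^{k-1}=q(1-O(k\delta))$. By~\eqref{eq:poisson},
\[
\ex_*\frac{Y^\pm}P\le\e^{\lambda(q/(1-q)-b)}=O(1)\enspace,\qquad\ex_*\frac{Y^0}P\le\e^{\lambda(q/(1-q)-2b)}=O(q)\enspace.
\]

Use $Y\le Y^++Y^-$, bound each indicator by a sum over the one or two entries responsible, and apply Mecke's formula. Given any one or two of its entries, a tuple is live with probability at most $2(1/2+2\delta)^{k-3}=O(q)$. So each tuple singled out, together with the choice of positions in it, costs a factor $\tO(\lambda q)=\tO(1)$. The entries singled out are independent uniform vertices. They contribute a factor of at most $2\gamma$ for a touch, $4\gamma^2+n^{-1/2}$ for a clash by~\eqref{eq:same}, and $\gamma$ for $X$. Since $\gamma\le\delta$, the lemma follows. \qed
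\end{proof}

\subsection{The contraction}

Let $\zeta=Z(G')/Z(G)$. The pairs of $G'$ that delete no edge of the star correspond to the pairs of $G$ whose cluster extends. All other pairs of $G'$ have total weight at most $\tau Z(G)$, where $\tau=(1+t)^d-1$. The ratio $\tau/P$ is of type $\nu$, since
\[
\ex\bigl[\tau(1-q)^{-d}\bigr]=\e^{\lambda q/(1-q)}\bigl(\e^{\lambda t/(1-q)}-1\bigr)\le Kt\enspace.
\]
So by Lemma~\ref{lem:pin} and~\eqref{eq:linear},
\[
\Delta:=\min\{1,|\zeta/z-1|\}\le\sqrt3\,\av{|f|}+\av{Y\one_{\rm clash}}/P+\nu\enspace.
\]
Put $U_n=\ex\av{|f|^2}+\ex\Delta^2$. For $a,b\ge0$ we have $\min\{1,a+b\}^2\le2a^2+2b$. Hence Lemmata~\ref{lem:state} and~\ref{lem:comp} give
\begin{equation}\label{eq:U}
U_n\le\tO(1)\,M_n+\tO(\delta)\,(D_n+\Gamma_n)+\nu\enspace.
\end{equation}

Let $B$ be the event $\zeta<z/2$. Then $\Pr[B]\le4U_n$, and outside $B$ we have $1/\zeta\le2/P$. We now bound our three quantities at size $n+1$. By symmetry among the vertices, each can be computed at $v$.

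\paragraph{The quantity $\Gamma$.}
Consider a pair of $G'$ that extends a pair of $G$. The vertex $v$ can be free only if $Y^0=1$. Frozen vertices stay frozen, so the component of $v$ is contained in the union of $\{v\}$ and the old components of the live entries. Thus $\chi_v'\le Y^0(X+\log_n(1+kd))$. On $B$ we use $\chi_v'\le1$ instead. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:G}
\Gamma_{n+1}\le4U_n+\tO(q)\,\Gamma_n+\nu\enspace.
\end{equation}

\paragraph{The quantity $D$.}
Call a pair of $G$ {\em regular} if there is no clash, no touch, and no pin in the component of a live entry. Without a touch these components contain at most $kd\sqrt n$ vertices, and the pins are independent of them. So by Lemma~\ref{lem:comp}, the mass $J=\av{Y\one_{\rm irregular}}$ satisfies
\begin{equation}\label{eq:J}
\ex[J/P]\le\tO(1)\,\Gamma_n+\nu\enspace.
\end{equation}
A regular pair with $Y=1$ extends to a pair of $G'$ with the same state. This extension has $\xi_v'=\Psi+O(|\hat x-x_v'|)$ and $|\bar\xi'-\bar\xi|=O(kd/\sqrt n+|\bar x'-\bar x|)+o(1)$.

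The function $\Phi(a,b)=|a|^2/b$, with $\Phi(0,0)=0$, is homogeneous of degree one. It is Lipschitz on the cone $\{(a,b)\in\mathbb R^2\times\mathbb R:|a|\le2b\}$. Writing $\one_s$ for the indicator of the state $s$, we have
\[
\zeta\,\av{|(\xi'_v)^s|^2}'=\sum_s\Phi\bigl(\zeta\av{\xi_v'\one_s}',\ \zeta\av{\one_s}'\bigr)\enspace.
\]
Replace the arguments of $\Phi$ first by $(\av{\Psi\one_s},\av{Y\one_s})$ and then, using Lemma~\ref{lem:pin}, by $\av{\one_s}(\psi,y)$. All these points lie in the cone, and the total change, summed over $s$, is $O(J)+P\nu$. Therefore
\[
\zeta\,\av{|(\xi'_v)^s|^2}'\le\av{\Phi(\psi,y)}+O(J)+P\nu\enspace.
\]

Next, $\Phi(\psi,y)=O(P|f|^2)$ by~\eqref{eq:linear}. Indeed, if $|f|\le1/4$ then $y\ge P/2$, and otherwise we use $\Phi(\psi,y)\le2|\psi|$. Dividing by $\zeta$ outside $B$, and using $|\xi_v'|^2\le2$ on $B$, we get
\begin{equation}\label{eq:D}
D_{n+1}\le O(U_n)+\tO(1)\,\Gamma_n+\nu\enspace.
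\end{equation}

\paragraph{The quantity $M$.}
By symmetry, $M_{n+1}=\ex\av{\bar\xi'\cdot\xi_v'}'+o(1)$. Lemma~\ref{lem:pin} with $j=2$ gives $\ex\av{|\bar\xi-\bar\xi^s|^2}=O(L^{-1/2})$. Since $\bar\xi$ and $\bar\xi'$ are $O(\delta)$, the same comparison of pairs yields
\[
\zeta\,\av{\bar\xi'\cdot\xi_v'}'=\av{\bar\xi^s\cdot\psi}+O(\delta J)+P\nu\enspace.
\]
We divide by $\zeta$ outside $B$. The event $B$ itself contributes $O(\delta U_n)$ to $M_{n+1}$.

Now $|\one_{B^c}/\zeta-1/z|\le2\Delta/z$, and $|\bar\xi^s\cdot\psi|/z=O(\delta|f|)$. So replacing $\one_{B^c}/\zeta$ by $1/z$ in the main term costs $O(\delta)\,\ex[\Delta\av{|f|}]=O(\delta U_n)$. After this replacement the second bound of Lemma~\ref{lem:state} applies. Together with~\eqref{eq:J}, it gives
\begin{equation}\label{eq:M}
M_{n+1}\le\tO(\delta)\,(U_n+\Gamma_n+D_n)+\nu\enspace.
\end{equation}

\paragraph{Combining the bounds.}
Let $U,\Gamma,D,M$ be the upper limits of the four sequences as $n\to\infty$ and then $L,R\to\infty$. These are finite. Let $S$ be their sum. By~\eqref{eq:M}, $M\le\tO(\delta)S+Kt$. The same bound follows for $U$ by~\eqref{eq:U}, then for $\Gamma$ by~\eqref{eq:G}, and then for $D$ by~\eqref{eq:D}. Hence $S\le\tO(\delta)S+Kt$. Since $\delta$ is exponentially small in $k$, for $k\ge k_0$ we conclude that
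\begin{equation}\label{eq:small}
U+\Gamma+D+M\le Kt\enspace.
\end{equation}

\subsection{The increments}\label{sec:incr}

Let $\zeta_1=Z(G+e)/Z(G)$ for a uniformly random edge $e$. If $G$ is good, then $t\le\zeta_1\le3$, and $t^d/2\le\zeta\le2(1+t)^d$ for any $d$ new edges at $v$. So on good hypergraphs the logarithms are at most $(d+1)\ln(1/t)$ in absolute value. Other hypergraphs contribute $o(1)$ to their expectations, by Lemma~\ref{lem:good} and the trivial bound on $\ln Z$.

Start from the hypergraph formed by the edges of $G(n+1,r)$ that avoid the last vertex. Adding that vertex gives $G(n+1,r)$. Raising the expected number of edges by $(k-1)r+o(1)$ instead gives $G(n,r)$. All the hypergraphs on $[n]$ involved are within $o(1)$ of $G(n,r)$ in total variation. Therefore
\begin{equation}\label{eq:incr}
(n+1)F_{n+1}(r)-nF_n(r)=\ex\ln\zeta-(k-1)\,r\,\ex\ln\zeta_1+o(1)\enspace.
\end{equation}

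If $\Delta<1/2$ then $|\ln(\zeta/z)|\le2\Delta$. Also $\Pr[\Delta\ge1/2]\le4U_n$ and $|\ln z|\le d+1$. By Cauchy--Schwarz,
\[
|\ex\ln\zeta-\ex\ln z|\le K\sqrt{U_n}\,\ln(1/t)+o(1)\enspace.
\]

Up to $o(1)$, the ratio $\zeta_1$ equals $t$ plus the mass of the pairs whose cluster survives $e$. Unless two entries of $e$ lie in one component, a cluster survives exactly when $e$ is not entirely frozen to one color. Let $z_1=1-2\prod_{w\in e}x_w\ge1-q$. By~\eqref{eq:same} and Lemma~\ref{lem:pin}, and since $\zeta_1\ge t$,
\[
|\ex\ln\zeta_1-\ex\ln z_1|\le K\bigl(t+\Gamma_n+\sqrt{D_n}+\nu\bigr)\ln(1/t)\enspace.
\]

Finally, $\ex\ln z-(k-1)r\,\ex\ln z_1\to\Sigma(r)$ as $n\to\infty$ and then $R\to\infty$. By~\eqref{eq:small}, the increments~\eqref{eq:incr} are thus within $K\sqrt t\,\ln(1/t)+o(1)$ of $\Sigma(r)$. Averaging over $n$ proves the lemma. \qed

\section{Proof of Lemma~\ref{lem:delete}}

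For $k$-SAT this implication was proved by OpenAI~\cite{OAI} when $k=3$, and extended to all $k$ by Panchenko~\cite{Pan2}, building on Carenini's comparison of short and full clauses~\cite{Car}. We follow their plan of bounding the time gained by each deleted vertex, and we use the vertex classes of Zakharov~\cite{Zak}. One new step is needed. In $k$-SAT the two values of a variable are blocked by independent sets of clauses, whereas here the same edges block both colors. Section~\ref{sec:block} deals with this.

In this section $K$ may also depend on $r$. Let uniform edges from $[n]^k$ arrive at rate one, and let $G_s$ be the hypergraph at time $s$, so that $G_{rn}$ is $G(n,r)$. Let $\del(G)$ be the least number of vertices whose removal, along with their edges, leaves $G$ 2-colorable. Clearly $\del(G)\le\mono(G)$.

\subsection{Lifetimes}

Fix a vertex $v$ and an integer $1\le j\le n/2$. A {\em candidate} is a map $\sigma:[n]\setminus\{v\}\to\{+1,-1,0\}$ with fewer than $j$ zeros. A tuple is monochromatic under $\sigma$ if its entries are all $+1$ or all $-1$, and a monochromatic edge eliminates $\sigma$.

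The {\em lifetime} $\ell(S)$ of a set $S$ of candidates is the expected time until newly arriving edges that avoid $v$ have eliminated all of $S$. Thus $\ell(\emptyset)=0$. There are at most $3^n$ candidates and each is eliminated at rate at least $5^{-k}$, so
\begin{equation}\label{eq:life}
1\le\ell(S)\le Kn\qquad\mbox{for }S\ne\emptyset\enspace.
\end{equation}

Let $T$ be a uniform $(k-1)$-tuple avoiding $v$. We consider two ways of restricting $S$ to a subset $S[T]$. In a restriction of {\em type 1} we discard $\sigma$ if $T$ is monochromatic. In a restriction of {\em type 2} a color $c(\sigma)$ is prescribed for each candidate, and we discard $\sigma$ if $T$ is monochromatic in that color. We claim that
\begin{equation}\label{eq:drop}
\ex\bigl[\ell(S)-\ell(S[T])\bigr]\le2\,\ell(S)^{1-b}\enspace,
\end{equation}
with $b=1/2$ for type 1 and $b=2/3$ for type 2.

For $S\ne\emptyset$, put $w$ and $w'$ in the same class if $\sigma_w=\sigma_{w'}\ne0$ for all $\sigma\in S$. Let $\rho_i$ be the densities of the classes, so that $\sum\rho_i\le1$. One random edge avoiding $v$ eliminates all of $S$ with probability $\kappa(S)=\sum\rho_i^k$. For type 1, Jensen's inequality gives
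\[
\Pr[S[T]=\emptyset]=\sum_i\rho_i^{k-1}\le\kappa(S)^{(k-2)/(k-1)}\le\kappa(S)^{1/2}\enspace.
\]
For type 2, $S[T]$ is empty only if $T$ lies within one particular class. This has probability at most $\kappa(S)^{(k-1)/k}\le\kappa(S)^{2/3}$.

Now run the edge process independently of $T$. Let $S_s$ be the part of $S$ that remains at time $s$, and let $\tau$ be the time at which it becomes empty. Edges avoiding $v$ arrive at rate at least $1/2$, and exactly one of them empties the set. So $\ex\int_0^\tau\kappa(S_s)\,{\rm d}s\le2$. The left side of~\eqref{eq:drop} equals
\[
\int_0^\infty\Pr\bigl[S_s\ne\emptyset,\ S_s[T]=\emptyset\bigr]\,{\rm d}s\le\ex\int_0^\tau\kappa(S_s)^b\,{\rm d}s\le2\,(\ex\tau)^{1-b}
\]
by H\"older's inequality. This proves the claim.

\subsection{Blocking a vertex}\label{sec:block}

The edges at $v$ {\em block} $S$ if no member of $S$ can be extended by a color for $v$ without making one of these edges monochromatic. We show that for every fixed $S\ne\emptyset$ and every time $s\le rn$,
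\begin{equation}\label{eq:block}
\Pr[\mbox{the edges of $G_s$ at $v$ block $S$}]\le K\,\ell(S)^{-7/6}\enspace.
\end{equation}

The edge $(v,\ldots,v)$ is present with probability at most $Kn^{-2}$, so by~\eqref{eq:life} we may exclude it. Condition on the number $d$ of edges at $v$, and reveal them one at a time. We maintain a subset of $S$, initially $S$ itself.

For each edge we try to restrict the current set by the tuple of its other entries. We {\em reject} the edge, and leave the set unchanged, if the edge contains $v$ more than once or if the lifetime would drop by more than $\ell(S)/(d+1)$. The set therefore never becomes empty. Up to the first rejection we use restrictions of type 1. At the first rejection we pick an entry $w\ne v$ of the rejected edge, and prescribe for each $\sigma$ a color $c(\sigma)\ne\sigma_w$. From then on we use restrictions of type 2.

Suppose that at most one edge is rejected, and take any $\sigma$ in the final set. Give $v$ the color $c(\sigma)$, or either color if there was no rejection. Then no edge at $v$ is monochromatic. So blocking requires two rejections.

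By~\eqref{eq:drop}, Markov's inequality and~\eqref{eq:life}, each step is a rejection with conditional probability at most
\[
2(d+1)\,\ell(S)^{-b}+K/n\le K(d+1)\,\ell(S)^{-b}\enspace.
\]
The first rejection has $b=1/2$ and the second has $b=2/3$. So two rejections have probability at most $K(d+1)^4\ell(S)^{-7/6}$. Since $d$ is Poisson with bounded mean,~\eqref{eq:block} follows.

\subsection{The main proof}

Let $W_j$ be the amount of time in $[0,rn]$ during which $\del(G_s)=j$. As $\del(G_s)$ is nondecreasing, for any $h>0$ we have
\[
\ex W_j\le h+\int_0^{rn}\Pr[\del(G_s)=\del(G_{s+h})=j]\,{\rm d}s\enspace.
\]
On the event in the integrand, at least $j$ vertices $v$ satisfy $\del(G_{s+h}-v)<j$, namely those of an optimal set. By symmetry, the integrand is at most
\[
\frac nj\,\Pr[\del(G_s)=j,\ \del(G_{s+h}-v)<j]\enspace.
\]

Let $S_s$ be the set of all candidates not eliminated by $G_s-v$, and let $\ell_s=\ell(S_s)$. The last event implies that the edges of $G_s$ at $v$ block $S_s$, and that $S_{s+h}\ne\emptyset$. These two events are independent given $S_s$. By~\eqref{eq:block} and Markov's inequality,
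\[
\ex W_j\le h+\frac{Kn}j\;\ex\int_0^{\infty}\one\{\ell_s>0\}\;\ell_s^{-7/6}\min\{1,\ell_s/h\}\,{\rm d}s\enspace.
\]

By the strong Markov property, the expected time during which $0<\ell_s\le x$ is at most $x$. We split the integral into the ranges $x/2<\ell_s\le x$ with $x=2^ih$, $i\in\mathbb Z$. Its expectation is then at most $K\sum_xx^{-1/6}\min\{1,x/h\}\le Kh^{-1/6}$. Choosing $h=(n/j)^{6/7}$ gives $\ex W_j\le K(n/j)^{6/7}$. Hence, for $0<\alpha\le1/2$,
\[
\ex\sum_{1\le j\le\alpha n}W_j\le K\alpha^{1/7}n\enspace.
\]

Let $r'<r$. By hypothesis, $\del(G_{rn})\le\alpha n$ w.h.p. If in addition $G_{r'n}$ is not 2-colorable, then the last sum is at least $(r-r')n$. Therefore
\[
\Pr[G(n,r')\mbox{ is not 2-colorable}]\le\frac{K\alpha^{1/7}}{r-r'}+o(1)\enspace.
\]
Since $\alpha$ is arbitrary, $G(n,r')$ is 2-colorable w.h.p. Since $r'<r$ is arbitrary, $r\le r_k$. \qed

\section{Conclusions}

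For large $k$, the thresholds of hypergraph 2-colorability and NAE $k$-SAT coincide with each other and with the survey propagation prediction. The proof uses the second moment method only to supply exponentially many clusters at one density. The cavity argument then follows their number up to the threshold. All its estimates are averaged over the edges of a new vertex, so vertices of unusual degree need no special treatment. Two questions remain.\medskip

\noindent$\bullet$ We have not computed $k_0$, and our estimates would give a large value. For $k<k_0$ we have only the upper bound $r_k\le r_k^*$ and the variational formula of Theorem~\ref{thm:all}. The calculations of~\cite{GDSZ} suggest that $r_k=r_k^*$ exactly when $k\ge5$. We prove neither this nor $r_k=\rnae$ for small $k$.\smallskip

\noindent$\bullet$ Our argument needs clusters that are mostly frozen and nearly orthogonal, and one density at which they are known to be numerous. It would be interesting to carry it out for colorings of random graphs with many colors, where the overlap of two colorings is a matrix.

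\end{document}
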